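\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb,enumitem,hyperref}
\usepackage[margin=1.25in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Area}{Area}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bn}{\mathbf{n}}

\begin{document}
\title{An Abundance Theorem for Minimal Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a minimal immersion of the two-sphere into a Riemannian manifold of dimension at least three. We show that if it is unstable and has no Jacobi fields, then every neighbourhood of its image contains infinitely many minimal spheres, none of which is a multiple cover. The same holds for orientable minimal surfaces of any prescribed genus.

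It follows that, for an open and dense set of metrics, the three-sphere contains infinitely many immersed minimal surfaces of each genus, including genus zero. The surfaces consist of many copies of one sphere joined by catenoidal necks, which are placed by minimizing a Coulomb energy.
\end{abstract}
\maketitle

\section{Introduction}
Let $(M,g)$ be a smooth Riemannian $n$-manifold, $n\geq 3$. By a minimal map we mean a non-constant, weakly conformal harmonic map from a closed connected surface to $M$. Such a map is \emph{prime} if it is somewhere injective, that is, if some regular point is the only preimage of its image. The factorization theorem of Gulliver-Osserman-Royden \cite{GOR}, extended by Sagman \cite{Sa} to harmonic maps and to orientation reversing symmetries, writes every minimal map as a branched cover of a prime one.

Composing one minimal sphere with rational functions produces infinitely many, so the meaningful problem is to count the primes. For closed geodesics the corresponding count is understood: a generic metric on a closed manifold with finite fundamental group has infinitely many prime closed geodesics \cite{Ra}. Moore's study of prime minimal maps \cite{M1,M3}, which is one of the motivations for \cite{Sa}, aims at a parallel theory for surfaces of a fixed genus. We prove the analogous existence theorem in dimension three.

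A minimal immersion is \emph{nondegenerate} if it has no non-zero normal Jacobi field. A metric is \emph{bumpy} if all of its closed minimal immersions are nondegenerate. Bumpy metrics are generic \cite{W1,W2}.

\begin{thm}\label{main}
Let $M$ be a closed $3$-manifold with finite fundamental group. There is a $C^\infty$-open and dense set of metrics on $M$, containing all bumpy metrics, with the following property. For every $\gamma\geq 0$, the closed orientable surface of genus $\gamma$ admits infinitely many prime minimal immersions into $M$, with distinct images and unbounded areas. In particular, there are infinitely many prime minimal spheres.
\end{thm}

Some condition on the metric is needed, because the only immersed minimal spheres in the round $S^3$ are the equators \cite{Al}. Nor can the immersions be replaced by embeddings. By the compactness theorem of Choi-Schoen \cite{ChS}, a bumpy metric of positive Ricci curvature on $S^3$ has only finitely many embedded minimal surfaces of each genus.

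Theorem \ref{main} comes from a local result that holds in every codimension. It requires no symmetry, and the metric is not perturbed.

\begin{thm}\label{local}
Let $f:S^2\to (M,g)$ be a nondegenerate and unstable minimal immersion of area $A$, and let $\gamma\geq 0$. There is a $c>0$ such that, for every sufficiently large odd integer $N$, the closed orientable surface of genus $\gamma$ admits a prime minimal immersion $f_N$ with
$$0<(N-\gamma+1)A-\Area(f_N)<e^{-cN}.$$
The image of $f_N$ lies within distance $e^{-cN}$ of $f(S^2)$ and is not contained in $f(S^2)$.
\end{thm}

In higher dimensions this has the following consequence.

\begin{thm}\label{higher}
Let $M$ be a closed manifold of dimension $n\geq 4$ whose universal cover is not contractible. The property in Theorem \ref{main} holds on a $C^\infty$-open set of metrics that is $C^1$-dense among all metrics and $C^\infty$-dense among metrics of positive isotropic curvature.
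\end{thm}

For instance, a generic metric near the round one on $S^n$ has infinitely many prime minimal spheres, for every $n\geq 3$. Theorem \ref{local} also applies to explicit metrics.

\begin{ex}
Self-shrinkers of mean curvature flow are the minimal surfaces for the metric $e^{-|x|^2/4}|dx|^2$ on $\mathbb{R}^3$. On the sphere of radius $2$, the Jacobi operator is a positive multiple of $-\Delta-1$, and $-\Delta$ has eigenvalues $k(k+1)/4$. This sphere is therefore nondegenerate and unstable, and there are infinitely many closed immersed self-shrinkers of each genus. Rotational families in genus $0$ and $1$ are due to Drugan-Kleene \cite{DK}.
\end{ex}

\subsection{Minimal spheres}
Sacks and Uhlenbeck \cite{SU} found one minimal sphere in each closed manifold with non-contractible universal cover. In $S^3$, Simon and Smith \cite{Sm} found an embedded one. For bumpy metrics on $S^3$, Haslhofer-Ketover \cite{HK} obtained two embedded spheres and Wang-Zhou \cite{WZ1} obtained four. See \cite{WZ2} for two spheres in an arbitrary metric, \cite{CLW} for finite lower bounds in higher genus, and \cite{PR,CZ} for min-max constructions in higher codimension.

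Yau's conjecture that a closed $3$-manifold contains infinitely many minimal surfaces was proved for generic metrics by Irie-Marques-Neves \cite{IMN} and in general by Song \cite{So}. These theorems give no uniform bound on the genus. To our knowledge, infinite families of a fixed genus were previously available only for special classes of metrics, such as symmetric ones or those designed to carry many stable surfaces \cite{CM,Kr}.

\subsection{Stars vs. doublings}
Our construction descends from the doubling method of Kapouleas-Yang \cite{KY}, Kapouleas \cite{Ka}, and Kapouleas-McGrath \cite{KM}. There, two copies of a minimal surface are joined by many small catenoids, and the sheets are modelled on Jacobi fields with logarithmic poles. The closest earlier work is that of Chu and Stern \cite{CS}. They choose the necks by minimizing a Coulomb energy, and so double two-sided embedded surfaces of index one in generic $3$-manifolds. The logarithmic ansatz is taken from \cite{Ka,KM}, and the idea of minimizing such an energy from \cite{CS}.

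Small necks can only be balanced when there are many of them, so these doublings have large genus. Our starting point is that only one sheet needs to carry many necks. We take a central copy of $f$ and attach a separate copy, which we call a leaf, to each neck. The resulting star of spheres is again a sphere. Instability of $f$ lets the central sheet balance the pull of its necks, while nondegeneracy lets each leaf absorb a single force. To obtain genus $\gamma$, we give one leaf $\gamma+1$ necks.

Two difficulties remain.
\begin{enumerate}[label=(\roman*)]
\item With arbitrary index and codimension, the charges in the Coulomb energy are vectors. Opposite charges attract, and the energy is unbounded below. In Section 3 we regularize it with the heat kernel and show that the regularization does not affect the configurations of lowest energy.
\item We have no control on the Hessian of the energy at these configurations. In Section 4 we therefore reduce the minimal surface equation to the critical point equation of a function of the neck parameters. In Section 5 we find a critical point by a connectedness argument.
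\end{enumerate}
The necks are exponentially small in their number $N$. We can thus afford to lose any fixed power of $N$ in the estimates, and this keeps the analysis short.

\subsection{Future directions}
For $n\geq 4$ we do not obtain $C^\infty$-density without a curvature hypothesis. It would suffice to know that a generic metric on a closed manifold with finite fundamental group has an unstable \emph{immersed} minimal sphere. An unstable harmonic sphere is not enough for our argument, since it might be a branched cover of a stable one. It would also be interesting to find the growth rate of the number of prime spheres as a function of area. Theorem \ref{local} gives a linear lower bound.

\section{Minimal Spheres and the Jacobi Operator}
Until subsection 5.3, we fix $f$ and $\gamma$ as in Theorem \ref{local}. The positive constants $c,C$ depend only on $f,g,\gamma$ and may change from line to line. The integer $N$ is always taken sufficiently large.

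\subsection{Prime maps}
We use the factorization theorem in the following form. See \cite[Proposition 3.24]{GOR}, \cite[Section 4]{M1}, and \cite[subsection 4.3]{Sa}.

\begin{thm}\label{factor}
Every minimal map is a conformal branched covering onto a closed, possibly non-orientable surface, followed by a prime minimal map.
\end{thm}

The quotients in \cite{Sa} are allowed to have boundary. This does not happen for minimal maps, since a weakly conformal map that is invariant under a reflection has zero derivative along the fixed curve. In particular, the immersion $f$ is either prime or the double cover of a prime immersion of $\mathbb{RP}^2$.

\subsection{The Green's function}
Write $\Sigma$ for $S^2$ with the induced metric $g_\Sigma$ and distance $d$, and let $E\to\Sigma$ be the normal bundle. After pulling back $g$ by the normal exponential map, we work in a neighbourhood of the zero section of $E$. The second variation of area is $\int_\Sigma\langle Lu,u\rangle$, where
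$$L=\nabla^*\nabla-B$$
and $B$ is a symmetric endomorphism of $E$. By hypothesis, $L$ is invertible and has a negative eigenvalue.

Each $p\in\Sigma$ determines coordinates $(x,y)\in T_p\Sigma\times E_p$ on $E$, in which $(x,y)$ is the parallel transport of $y$ along the geodesic from $p$ to $\exp_px$. They depend smoothly on $p$, the metric $g$ is Euclidean at the origin, and
\begin{equation}\label{Lcoord}
L=-\Delta_x+O(|x|^2)\partial^2+O(|x|)\partial+O(1).
\end{equation}
Let $G(q,p):E_p\to E_q$ be the kernel of $2\pi L^{-1}$. In these coordinates,
\begin{equation}\label{green}
G(x,p)=-\log|x|\cdot\mathrm{Id}+R(p)+O(|x|),
\end{equation}
where $R$ is a smooth symmetric endomorphism of $E$. The remainder keeps its order under repeated application of $|x|\partial$.

Let $P(q,p)$ be parallel transport along a shortest geodesic. The heat kernel $H_t$ of $L$ satisfies
$$H_t=\frac{1}{4\pi t}e^{-d^2/4t}P+O(1),\qquad |\nabla H_t|\leq Ct^{-3/2},$$
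uniformly for $0<t\leq1$ (see \cite[Chapter 2]{BGV}). Let $G_t$ be the kernel of $2\pi L^{-1}e^{-tL}$, so that $G_0=G$ and $\partial_tG_t=-2\pi H_t$. Integrating, for $0<t\leq 1$ we get
\begin{equation}\label{Gt}
|G_t|\leq C(1+|\log t|),\qquad |\nabla G_t|\leq Ct^{-1/2}.
\end{equation}
For $0\leq t<t'\leq 1$, the kernel $G_t-G_{t'}$ is positive semidefinite, and
\begin{equation}\label{Gdiff}
G_t-G_{t'}=k_{t,t'}(d)P+O(t'),\qquad k_{t,t'}(d)=\frac12\int_t^{t'}e^{-d^2/4u}\,\frac{du}{u}.
\end{equation}

\subsection{Configurations}
Put $K=N-\gamma$. Our surfaces will have sheets indexed by $\alpha=0,\dots,K$ and necks indexed by $i=1,\dots,N$. The necks on sheet $\alpha$ form a set $I_\alpha$, where
$$I_0=\{1,\dots,N\},\qquad I_1=\{1,\dots,\gamma+1\},\qquad I_\alpha=\{\gamma+\alpha\}\quad(2\leq\alpha\leq K).$$
Neck $i$ joins the central sheet $0$ to exactly one leaf $\alpha(i)\geq1$. For $i\neq j$, let $n_{ij}$ be the number of sheets that carry both necks. Thus $n_{ij}=2$ if $i,j\in I_1$, and $n_{ij}=1$ otherwise.

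\begin{defn}
A configuration $\xi=(p,\tau)$ consists of distinct points $p_1,\dots,p_N\in\Sigma$ and non-zero vectors $\tau_i\in E_{p_i}$. Its size is $s=|\tau|=(\sum_i|\tau_i|^2)^{1/2}$. We set
$$W(\xi)=\sum_i|\tau_i|^2\Big(1+2\log\frac{2}{|\tau_i|}\Big)+2\sum_i\langle R(p_i)\tau_i,\tau_i\rangle+\sum_{i\neq j}n_{ij}\langle G(p_i,p_j)\tau_j,\tau_i\rangle.$$
\end{defn}

The vector $\tau_i$ will give the axis and waist radius of a catenoid at $p_i$, and $\pi W$ will be the area saved by the necks, to leading order. Writing $\tau=s\sigma$, we have
\begin{equation}\label{WE}
W=s^2\Big(1+2\log\frac2s+\cE(p,\sigma)\Big),
\end{equation}
where the \emph{Coulomb energy} $\cE$ is
$$\cE(p,\sigma)=-\sum_i|\sigma_i|^2\log|\sigma_i|^2+2\sum_i\langle R(p_i)\sigma_i,\sigma_i\rangle+\sum_{i\neq j}n_{ij}\langle G(p_i,p_j)\sigma_j,\sigma_i\rangle.$$

\section{The Coulomb Energy}
Let $\cX$ be the compact manifold of all $\omega=(p,\sigma)$ with $p\in\Sigma^N$, $\sigma_i\in E_{p_i}$, and $\sum_i|\sigma_i|^2=1$. Here points may coincide and charges may vanish. Note that $\sum_i|\sigma_i|\leq\sqrt N$. This section produces a well for $\cE$ in which neither degeneration occurs.

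\begin{prop}\label{well}
There are a compact set $X\subset\cX$ and a point $\omega_*\in X$ such that
\begin{enumerate}[label=(\roman*)]
\item on $X$, we have $d(p_i,p_j)>N^{-5}$ for $i\neq j$, and $|\sigma_i|>N^{-1}$ for all $i$,
\item $-CN\log N\leq\cE\leq-cN$ on $X$, and
\item $\cE\geq\cE(\omega_*)+\frac12N^{-3}$ on the topological boundary $\partial X$.
\end{enumerate}
\end{prop}

\subsection{Regularization}
Let $\cE_t$ be the continuous function on $\cX$ obtained from $\cE$ by replacing $G$ with $G_t$. We use three scales,
$$t_0=N^{-12},\qquad t_1=N^{-10},\qquad t_2=N^{-6}.$$
Let $\omega_*$ minimize $\cE_{t_0}$, and define
$$\Lambda=-\cE_{t_0}(\omega_*),\qquad X=\{\cE_{t_0}\leq-\Lambda+N^{-3}\}.$$
The next lemma is the only place where instability is used.

\begin{lem}\label{depth}
$cN\leq\Lambda\leq CN\log N$.
\end{lem}
\begin{proof}
The first sum in $\cE_{t_0}$ lies in $[0,\log N]$ and the second is bounded, so the upper bound follows from (\ref{Gt}). For the lower bound, take $\phi\neq0$ with $L\phi=-\ell\phi$, $\ell>0$. The average over $p\in\Sigma^N$ of $\sum_{i\neq j}\langle G_{t_0}(p_i,p_j)\phi(p_j),\phi(p_i)\rangle$ equals
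$$-2\pi\ell^{-1}e^{\ell t_0}A^{-2}N(N-1)\|\phi\|_{L^2}^2\leq-cN^2.$$
Choose a $p$ at which the sum is at most its average, and let $\sigma$ be the normalization of $(\phi(p_i))_i$. Since $\sum_i|\phi(p_i)|^2\leq CN$, and only boundedly many $n_{ij}$ differ from $1$, we obtain $\cE_{t_0}(p,\sigma)\leq-cN+C\log N$.
\end{proof}

\begin{lem}\label{heat}
On $X$, we have $\cE_{t_0}-\cE_t\leq2N^{-3}$ for all $t\in[t_0,t_2]$.
\end{lem}
\begin{proof}
Consider a minimum point of $\cE_t$. Move one point $p_i$ along a geodesic, transporting $\sigma_i$ in parallel, and take the second derivative. Let $\Delta^h\cE_t\geq 0$ be the sum of these derivatives over all $i$ and over an orthonormal pair of directions at each $p_i$. The first sum in $\cE_t$ contributes nothing and the second contributes $O(1)$. In each of its two variables, $G_t$ satisfies $\partial_tG_t=-\nabla^*\nabla G_t+BG_t$. By (\ref{Gt}),
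$$0\leq\Delta^h\cE_t=2\partial_t\cE_t+O(N\log N).$$
Hence the Lipschitz function $t\mapsto\min\cE_t$ has derivative at least $-CN\log N$ almost everywhere on $[t_0,t_2]$. On this interval we conclude that $\min\cE_t\geq-\Lambda-N^{-3}$, and the lemma follows from the definition of $X$.
\end{proof}

\subsection{The charges}
Fix $(p,\sigma)\in X$ and consider the potential
$$U=\sum_jG_{t_0}(\cdot,p_j)\sigma_j.$$

\begin{lem}\label{charges}
For every $i$, we have $|\Lambda\sigma_i+U(p_i)|\leq C\log N$ and $|\sigma_i|\geq\frac12N^{-1/2}$.
\end{lem}
\begin{proof}
Extend $\cE_{t_0}+\Lambda$ to a function $\cH$ that is homogeneous of degree two in the charges. Then $\cH\geq0$ everywhere and $\cH(p,\sigma)\leq N^{-3}$. If we replace $(p_i,\sigma_i)$ by $(q,e)$ and keep the other data fixed, $\cH$ becomes a constant plus
\begin{equation}\label{one}
\Lambda|e|^2+2\langle U_i(q),e\rangle+Q(q,e),\qquad U_i=\sum_{j\neq i}n_{ij}G_{t_0}(\cdot,p_j)\sigma_j.
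\end{equation}
Here $Q$ comes from the first two sums in $\cE$, normalized by $Q(q,0)=0$. It is $C$-Lipschitz in $e$ for $|e|\leq2$. Indeed, the first sum extends as $\sum_j|\sigma_j|^2\log(|\sigma|^2/|\sigma_j|^2)$, whose gradient in $\sigma_i$ is $2\sigma_i\log(|\sigma|^2/|\sigma_i|^2)=O(|\sigma|)$.

Take $q=p_i$ and move $\sigma_i$ a distance $1/\Lambda$ in the direction opposite to $\Lambda\sigma_i+U_i(p_i)$. Since $\cH$ cannot drop by more than $N^{-3}$,
\begin{equation}\label{EL}
2|\Lambda\sigma_i+U_i(p_i)|\leq1+C+\Lambda N^{-3}\leq C.
\end{equation}
By (\ref{Gt}), $|U_i-U|\leq C\log N$ everywhere. This proves the first assertion, and it also gives
$$U_i(p_j)=-\Lambda\sigma_j+O(\log N)\quad\text{for all }i,j.$$

Suppose now that $|\sigma_i|<\frac12N^{-1/2}$. By (\ref{EL}), the value of (\ref{one}) at $(p_i,\sigma_i)$ is at least $-\Lambda/(4N)-CN^{-1/2}$. Choose $j$ with $|\sigma_j|\geq N^{-1/2}$. At $q=p_j$ and $e=N^{-1/2}\sigma_j/|\sigma_j|$, the value is at most $-\Lambda/N+CN^{-1/2}\log N$. Since $\Lambda\geq cN$, this replacement lowers $\cH$ by a fixed positive amount, which is impossible.
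\end{proof}

\subsection{Separation}
We apply Lemma \ref{heat} twice. At the scale $t_2$ it shows that nearby charges are almost parallel, and hence repel. At the scale $t_1$ it then keeps them apart.

\begin{lem}\label{align}
If $d(p_i,p_j)\leq N^{-4}$, then $\langle P(p_i,p_j)\sigma_j,\sigma_i\rangle\geq1/(8N)$.
\end{lem}
\begin{proof}
Put $G'=G_{t_0}-G_{t_2}$. The sum $\sum_{k,l}\langle G'(p_k,p_l)\sigma_l,\sigma_k\rangle$ over all pairs differs from $\cE_{t_0}-\cE_{t_2}$ only by its diagonal terms and by terms with $k,l\in I_1$. By Lemma \ref{heat} and (\ref{Gt}), it is at most $C\log N$. As $G'$ is positive semidefinite, the Cauchy-Schwarz inequality gives, for every $q\in\Sigma$,
$$\Big|\sum_lG'(q,p_l)\sigma_l\Big|^2\leq|G'(q,q)|\sum_{k,l}\langle G'(p_k,p_l)\sigma_l,\sigma_k\rangle\leq C\log^2N.$$
Thus $U$ is within $C\log N$ of $\sum_lG_{t_2}(\cdot,p_l)\sigma_l$. The covariant derivative of the latter section is at most $Ct_2^{-1/2}\sqrt N=CN^{7/2}$. It follows that $|U(p_i)-PU(p_j)|\leq C\log N$. By Lemmas \ref{depth} and \ref{charges},
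$$|\sigma_i-P\sigma_j|\leq CN^{-1}\log N,$$
while $|\sigma_i|\geq\frac12N^{-1/2}$. This implies the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{well}]
Let $(p,\sigma)\in X$ and write $d_{ij}=d(p_i,p_j)$. For $d>N^{-4}$ we have $k_{t_0,t_1}(d)\leq t_1$. By (\ref{Gdiff}) and Lemmas \ref{heat} and \ref{align},
$$\frac1{8N}\sum_{i\neq j,\ d_{ij}\leq N^{-4}}k_{t_0,t_1}(d_{ij})\leq\cE_{t_0}-\cE_{t_1}+CNt_1\leq3N^{-3}.$$
Every term on the left is non-negative, and $k_{t_0,t_1}(d)\geq\frac12e^{-1/2}\log2$ for $d\leq N^{-5}$. Hence $d_{ij}>N^{-5}$ for all $i\neq j$. Together with Lemma \ref{charges}, this proves (i).

For $d>N^{-5}$ we have $k_{0,t_0}(d)\leq t_0$. Therefore (\ref{Gdiff}) gives $|\cE-\cE_{t_0}|\leq CN^{-11}$ on $X$. Now (ii) follows from Lemma \ref{depth}, and (iii) follows because $\cE_{t_0}=-\Lambda+N^{-3}$ on $\partial X$.
\end{proof}

\section{Catenoidal Necks}
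Call a configuration \emph{admissible} if
$$d(p_i,p_j)>N^{-5}\quad(i\neq j),\qquad|\tau_i|>s/N,\qquad e^{-N^2}<s<e^{-\sqrt N}.$$
We write $O^*(b)$ for a quantity bounded by $N^Cb$, uniformly over admissible configurations. Thus $\log s=O^*(1)$, and $O^*(s^a)$ tends to zero as $N\to\infty$ for every fixed $a>0$. In this section we prove the following reduction.

\begin{prop}\label{reduction}
To each admissible $\xi$ one can associate an immersion of the closed orientable surface of genus $\gamma$ and a number $\cA(\xi)$, smooth in $\xi$, such that
\begin{enumerate}[label=(\roman*)]
\item if $\xi$ is a critical point of $\cA$, the immersion is minimal and has area $\cA(\xi)$,
\item $\partial_\tau\cA=-\pi\,\partial_\tau W+O^*(s^{4/3})$, and
\item $\cA=(K+1)A-\pi W+O^*(s^{7/3}+e^{-N^2/3})$.
\end{enumerate}
\end{prop}

\subsection{The initial surface}
Define
$$u_0=-\sum_{j\in I_0}G(\cdot,p_j)\tau_j,\qquad u_\alpha=\sum_{j\in I_\alpha}G(\cdot,p_j)\tau_j\quad(\alpha\geq1).$$
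These sections solve $Lu=0$ away from their poles. Put $\delta=N^{-6}$. In the coordinates at $p_i$, for $|x|\leq\delta$, equation (\ref{green}) gives
\begin{equation}\label{expand}
u_0=\tau_i\log|x|+a_i+O^*(s|x|),\qquad u_{\alpha(i)}=-\tau_i\log|x|+b_i+O^*(s|x|),
\end{equation}
where
$$a_i=-R(p_i)\tau_i-\sum_{j\neq i}G(p_i,p_j)\tau_j,\qquad b_i=R(p_i)\tau_i+\sum_{j\in I_{\alpha(i)}\setminus\{i\}}G(p_i,p_j)\tau_j.$$
Let $e_\theta$ parametrize the unit circle of $T_{p_i}\Sigma$, and consider the Euclidean catenoid
$$\cC_i:\qquad x=|\tau_i|\cosh t\;e_\theta,\qquad y=b_i+\Big(t+\log\frac2{|\tau_i|}\Big)\tau_i.$$
Up to an error $O(s^3/|x|^2)$, its lower end is the graph of $-\tau_i\log|x|+b_i$, and its upper end is the graph of $\tau_i\log|x|+a_i+m_i$. The mismatch $m_i$ is
\begin{equation}\label{mismatch}
m_i=b_i-a_i+2\tau_i\log\frac2{|\tau_i|}=\frac12\,\partial_{\tau_i}W.
\end{equation}
The vectors $a_i,b_i,m_i$ and their derivatives in $p$ are $O^*(s)$. Their derivatives in $\tau$ are $O^*(1)$.

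Set $r=s^{2/3}$. Fix a smooth function $\chi$ equal to $1$ on $(-\infty,3]$ and to $0$ on $[4,\infty)$. On the central sheet, put $\chi_i=\chi(|x|/r)$ in the coordinates at $p_i$. All other cutoffs and interpolations below also use fixed profiles in $\log|x|$.

The immersed surface $S=S_\xi$ is made of
\begin{enumerate}[label=(\roman*)]
\item the graph of $u_0+\sum_im_i\chi_i$ over $\Sigma$ minus the disks of radius $2r$ about all the $p_i$,
\item for each $\alpha\geq1$, the graph of $u_\alpha$ over $\Sigma$ minus those disks with $i\in I_\alpha$, and
\item the parts $|x|\leq r$ of the catenoids $\cC_i$.
\end{enumerate}
We join the pieces by interpolating between graphs over the annuli $r\leq|x|\leq2r$. The graphs being joined differ by $O^*(sr+s^3/r^2)=O^*(s^{5/3})$.

The surface $S$ is connected and has Euler characteristic $2(K+1)-2N=2-2\gamma$. We orient it by giving every leaf the orientation opposite to that of the central sheet.

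Next we fix norms. On the catenoidal pieces, set $\rho=|x|$. On sheet $\alpha$, let $\rho$ equal $|x|$ within distance $\delta$ of the points $p_i$, $i\in I_\alpha$, and interpolate to the constant $\delta$ at distance $2\delta$. The $i$th \emph{neck} is the component of $\{\rho<\delta\}$ that contains the waist of $\cC_i$. Let $\mu$ be the metric on $S$ given by
$$dt^2+d\theta^2\quad(\rho\leq r),\qquad|x|^{-2}|dx|^2\quad(2r\leq\rho\leq4r),\qquad\rho^{-2}g_\Sigma\quad(\rho\geq5r),$$
interpolated in between. It has uniformly bounded local geometry, and each neck has length $O^*(1)$. Everywhere on $S$ we have $\rho\geq s/N$.

Let $V\to S$ be the Euclidean normal bundle of $\cC_i$ where $\rho\leq r$, and the vertical bundle $E$ where $\rho\geq2r$. In between, these two bundles make an angle $O(s^{1/3})$, and we interpolate. We give $V$ the Euclidean inner product of the coordinates, which on vertical vectors is that of $E$. For a section $v$ of $V$, let $S(v)$ be the surface obtained by adding $v$, in coordinates on the necks and fibrewise on the sheets.

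All H\"older norms have exponent $1/2$ and are taken with respect to $\mu$. We use $C^{2,1/2}$ for sections $v$ and $C^{0,1/2}$ for their images under second order operators. A bound that involves $\rho$ refers to the norm on a unit $\mu$-ball about the point in question.

Define the operator $\cM$ by
$$\frac{d}{d\epsilon}\Big|_{\epsilon=0}\Area(S(v+\epsilon w))=\int_S\langle\cM(v),w\rangle\,d\mu,$$
and let $\cD$ be its linearization at $v=0$. To describe $\cD$, we identify the $i$th neck with a part of $\cC_i$ by means of the coordinate $x$, and $V$ with the normal bundle of $\cC_i$ by orthogonal projection. That normal bundle is framed by
$$\bn=\big(-\operatorname{sech}t\;e_\theta,\ \tanh t\;\tau_i/|\tau_i|\big)$$
and the constant vectors of $E_{p_i}$ orthogonal to $\tau_i$. In this frame, the Euclidean Jacobi operator multiplied by $\rho^2$ is
$$\cD_iw=-(\partial_t^2+\partial_\theta^2)w-2\operatorname{sech}^2t\,\langle w,\bn\rangle\bn.$$
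We abbreviate $|x|^2\Delta_x\chi_i$ to $\Delta\chi_i$. This function is supported in the annulus $3r\leq|x|\leq4r$ of the central sheet.

\begin{lem}\label{estimates}
The following estimates hold.
\begin{enumerate}[label=(\roman*)]
\item $\cM(0)=-\sum_im_i\Delta\chi_i+O^*(s^{4/3})$.
\item $\cD=\rho^2L+O^*(s^{1/3})$ where $\rho\geq r$, and $\cD=\cD_i+O^*(\rho^2+s^{1/3})$ on the $i$th neck.
\item If $\|v\|\leq s^{5/4}$, then $S(v)$ is immersed and transverse to the fibres of $V$, and $D\cM(v)=\cD+O^*(s^{1/4})$.
\end{enumerate}
\end{lem}
\begin{proof}
Dilate the ambient coordinates by $1/\rho$ about a point of $S$. A unit $\mu$-ball about that point becomes a uniformly immersed surface. This surface, the transverse bundle $V$, and the ambient metric all have uniformly bounded derivatives. Under the dilation, both $v$ and $\cM(v)$ are divided by $\rho$. In the dilated picture $\cM(v)$ is a uniformly smooth function of the $2$-jet of $v$. Since $\|v\|/\rho\leq Ns^{1/4}$, part (iii) follows.

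Where $\rho\leq r$, we have $|x|+|y|=O^*(\rho)$, so the dilated metric is within $O^*(\rho)$ of the Euclidean one. Because $\cC_i$ is Euclidean minimal, $\cM(0)=O^*(\rho^2)=O^*(s^{4/3})$ and $\cD=\cD_i+O^*(\rho)$.

Where $\rho\geq r$, the surface is the graph of a section $Y=O^*(s)$. Taylor expansion about the zero section, which is minimal, gives
$$\cM(0)=\rho^2LY+O^*(s^2/r),\qquad\cD=\rho^2L+O^*(s/r).$$
For $\rho\geq4r$ we have $LY=0$. For $r\leq\rho\leq4r$, the section $Y$ is the sum of $\pm\tau_i\log|x|$, a constant, an error $O^*(s^{5/3})$ and, on the central sheet, $m_i\chi_i$. So (i) follows from (\ref{Lcoord}).

Finally, on the part of a neck where $\rho\geq r$, we have $\cD_i=-|x|^2\Delta_x+O(s/\rho)$, and $\rho^2L=-|x|^2\Delta_x+O(\rho^2)$ by (\ref{Lcoord}). This completes (ii).
\end{proof}

\subsection{The modified area}
We cannot expect a useful inverse for $\cD$, because sliding a neck along $\Sigma$ barely changes the area and the necks couple the sheets. We remove both effects by adding finitely many terms to the area. These terms will vanish at the solutions we eventually select.

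For a constant vector $b$ in the coordinates at $p_i$, let $b^\perp$ be its normal part along $\cC_i$. It satisfies $\cD_ib^\perp=0$. Fix a smooth $\beta\geq0$ supported in $(-1,1)$ with $\pi\int\beta(t)\operatorname{sech}^2t\,dt=1$. Writing $v^x$ for the $x$-component of $v$, set
$$Z_i(v)=\int_{\cC_i}\beta(t)\,v^x\,dt\,d\theta\in T_{p_i}\Sigma.$$
Then $Z_i(b^\perp)=b$ for $b\in T_{p_i}\Sigma$, and $Z_i(b^\perp)=0$ for $b\in E_{p_i}$.

The number $\kappa=\int|\nabla\chi_i|^2dx$ depends only on $\chi$. For a section $Y$ over the annulus $3r\leq|x|\leq4r$ of the central sheet, put
$$j_i(Y)=\frac1\kappa\int\nabla Y\cdot\nabla\chi_i\,dx\in E_{p_i}.$$
We have $j_i(e\chi_i)=e$ and $j_i(e\log|x|)=-2\pi e/\kappa$ for $e\in E_{p_i}$. Over this annulus $S(v)$ is the graph of $Y=u_0+m_i\chi_i+v$, and we define
\begin{equation}\label{J}
J_i(v)=j_i(Y)+\frac{2\pi}{\kappa}\tau_i=m_i+j_i(v)+O^*(s^{5/3}).
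\end{equation}
The error term is independent of $v$. The \emph{modified area} is
$$\cF(\xi,v)=\Area(S_\xi(v))+\frac12\sum_i|Z_i(v)|^2-\frac\kappa2\sum_i|J_i(v)|^2.$$
Its gradient in $v$ with respect to $d\mu$, and the linearization of this gradient at $0$, are
\begin{align*}
\cT(v)&=\cM(v)+\sum_i\beta Z_i(v)^\perp+\sum_iJ_i(v)\Delta\chi_i,\\
\cL v&=\cD v+\sum_i\beta Z_i(v)^\perp+\sum_ij_i(v)\Delta\chi_i.
\end{align*}
By (\ref{J}) and Lemma \ref{estimates}(i), the mismatch cancels:
\begin{equation}\label{T0}
\cT(0)=O^*(s^{4/3}).
\end{equation}

\begin{lem}\label{linear}
The operator $\cL:C^{2,1/2}\to C^{0,1/2}$ is invertible, and $\|\cL^{-1}\|=O^*(1)$.
\end{lem}
\begin{proof}
Given $h$ with $\|h\|\leq1$, we construct, linearly in $h$, a section of norm $O^*(1)$ whose image is $h+O^*(s^{1/3})$. A Neumann series then gives a right inverse of norm $O^*(1)$. This is an inverse, because $\cL$ is a finite rank perturbation of a symmetric elliptic operator and so has index zero.

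We first solve on the necks. On the complete catenoid $\cC_i$, consider
$$\cL_iw=\cD_iw+\beta Z_i(w)^\perp+j_i(w)\Delta\chi_i.$$
In the last term we identify $\bn$ with $\tau_i/|\tau_i|$, which changes that term by $O(s^{1/3})$. In our frame, $\cL_i$ preserves the splitting of sections into those independent of $\theta$ and those with zero mean on every circle.

On sections with zero mean, $j_i$ vanishes, and the quadratic form of $\cL_i$ is
$$\int\big(|\nabla w|^2-2\operatorname{sech}^2t\,\langle w,\bn\rangle^2\big)\,dt\,d\theta+|Z_i(w)|^2.$$
This form is coercive on $H^1$, with a constant depending only on $\beta$. That is immediate for the components orthogonal to $\bn$ and for Fourier modes of order at least two. The first mode of the $\bn$-component is governed by $-\partial_t^2+1-2\operatorname{sech}^2t$. This operator has essential spectrum $[1,\infty)$ and the positive null function $\operatorname{sech}t$, so its lowest eigenvalue is $0$, and this eigenvalue is simple and isolated. The corresponding sections are the $b^\perp$ with $b\in T_{p_i}\Sigma$, and $Z_i$ is injective on them. Coercivity follows.

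On sections independent of $\theta$, $Z_i$ vanishes and $\cD_i$ is an ordinary differential operator. Its null solutions are $\tanh t$ and $t\tanh t-1$ in the direction $\bn$, and $1$ and $t$ in the other directions. Variation of constants solves $\cD_iw=h$ with a bound that is polynomial in the length of the neck. On each unbounded null solution, $j_i$ equals $-2\pi/\kappa+o(1)$ times the corresponding unit vector. By subtracting a combination of these solutions we arrange that $j_i(w)=0$, and then $\cL_iw=\cD_iw$.

Let $\eta_i$ be a cutoff supported in the $i$th neck and equal to $1$ where $\rho\leq\delta/2$. The neck has area $O^*(1)$, so the last two paragraphs and the Schauder estimates give a solution of $\cL_iw_i=\eta_ih$ with $w_i=O^*(1)$ on the neck. Put $w=\sum_i\eta_iw_i$. By Lemma \ref{estimates}(ii), and because $\delta^{-1}=O^*(1)$,
$$h-\cL w=O^*(\rho^2+s^{1/3})\quad\text{on all of }S.$$
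Cutting off at $\rho\approx s^{1/6}$, we write $h-\cL w=h'+O^*(s^{1/3})$, where $h'=O^*(\rho^2)$ and $h'$ vanishes for $\rho\leq s^{1/6}$.

Now we solve on the sheets. Extend $\rho^{-2}h'$ by zero from sheet $\alpha$ to the closed surface $\Sigma$, and let $v_\alpha=L^{-1}(\rho^{-2}h')$. The source is $O^*(1)$ in $L^\infty$, so $v_\alpha=O^*(1)$ in $C^1(\Sigma,g_\Sigma)$. By the scaled Schauder estimates, $v_\alpha=O^*(1)$ in our norm, and
$$v_\alpha-v_\alpha(p_i)=O^*(r)\quad\text{for }r\leq|x|\leq5r,\ i\in I_\alpha.$$
Put $e_i=v_{\alpha(i)}(p_i)$ and $e_i'=e_i-v_0(p_i)$. Define $v$ to be $v_\alpha$ on each leaf, $e_i^\perp$ on the $i$th catenoidal piece, and $v_0+\sum_ie_i'\chi_i$ on the central sheet. These sections agree up to $O^*(s^{1/3})$ on the annuli $r\leq\rho\leq2r$, where we interpolate. Then
$$\cD v=h'-\sum_ie_i'\Delta\chi_i+O^*(s^{1/3}),\qquad Z_i(v)=0,\qquad j_i(v)=e_i'+O^*(r).$$
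Hence $\cL v=h'+O^*(s^{1/3})$, and $w+v$ is the required section.
\end{proof}

\subsection{The reduced function}
By Lemmas \ref{estimates}(iii) and \ref{linear}, the map $v\mapsto v-\cL^{-1}\cT(v)$ has Lipschitz constant $O^*(s^{1/4})$ on the ball $\|v\|\leq s^{5/4}$. By (\ref{T0}), it maps this ball into itself. So the ball contains a unique solution $v_\xi$ of $\cT(v)=0$, and
\begin{equation}\label{v}
v_\xi=O^*(s^{4/3}),\qquad Z_i(v_\xi)=O^*(s^{4/3}),\qquad J_i(v_\xi)=m_i+O^*(s^{4/3}).
\end{equation}
The construction involves no choice of frames and depends smoothly on $\xi$. By uniqueness, the implicit function theorem, and elliptic regularity, the $v_\xi$ form a smooth family of smooth sections. We associate to $\xi$ the immersion $S_\xi(v_\xi)$ and the number
$$\cA(\xi)=\cF(\xi,v_\xi).$$

\begin{proof}[Proof of Proposition \ref{reduction}]
Let $\xi(\epsilon)$ be a path through $\xi$ with velocity $(\dot p,\dot\tau)$. Dots on vectors denote covariant derivatives. Since $v_\xi$ is a critical point of $\cF(\xi,\cdot)$, we may compute $\dot\cA$ by differentiating $\cF(\xi(\epsilon),v(\epsilon))$ along any smooth path with $v(0)=v_\xi$.

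By transversality, we can choose $v(\epsilon)$ so that $S_{\xi(\epsilon)}(v(\epsilon))$ is a reparametrization of the fixed immersion $S_\xi(v_\xi)$. The area is then constant, so
\begin{equation}\label{dA}
\dot\cA=\sum_i\langle Z_i,\dot Z_i\rangle-\kappa\sum_i\langle J_i,\dot J_i\rangle.
\end{equation}
We claim that, along this path,
\begin{equation}\label{dZJ}
\dot Z_i=-\dot p_i+O^*\big(s^{1/3}|\dot p|+|\dot\tau|\big),\qquad\kappa\dot J_i=2\pi\dot\tau_i+O^*\big(s^{1/3}(|\dot p|+|\dot\tau|)\big).
\end{equation}

For the first estimate, work near the waist of $\cC_i$, in the moving coordinates centered at $p_i(\epsilon)$. In these coordinates the fixed surface has velocity $(-\dot p_i,0)+O^*(s|\dot p|)$, and the catenoid has velocity $O^*(s|\dot p|+|\dot\tau|)$. After dilation by $1/|\tau_i|$, the fixed surface is a normal graph of size $O^*(s^{1/3})$ over the catenoid. Therefore
$$\dot v=-\dot p_i^{\,\perp}+O^*\big(s^{1/3}|\dot p|+|\dot\tau|\big)\quad\text{for }|t|\leq1,$$
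and the estimate follows from the normalization of $Z_i$.

For the second estimate we must differentiate $j_i(Y)$, where $Y$ is a fixed section of $E$ that satisfies
$$Y=\tau_i\log|x|+a_i+m_i\chi_i+O^*(s^{4/3})\quad\text{for }2r\leq|x|\leq5r.$$
The motion of the coordinates contributes $O^*(s|\dot p|/r)=O^*(s^{1/3}|\dot p|)$. The change of $r$ contributes $\kappa^{-1}\int\nabla Y\cdot\nabla\dot\chi_i\,dx$, where $\dot\chi_i$ is supported in $3r\leq|x|\leq4r$ and has size $O(|\dot\tau|/s)$. The first two terms of $Y$ are harmonic and contribute nothing to this integral. The third contributes nothing because $\kappa$ is independent of $r$. The last contributes $O^*(s^{1/3}|\dot\tau|)$. This proves (\ref{dZJ}).

By (\ref{dZJ}), the linear map $(\dot p,\dot\tau)\mapsto(\dot Z,\dot J)$ is within $O^*(s^{1/3})$ of a block triangular map whose inverse has norm $O^*(1)$. It is therefore invertible. At a critical point of $\cA$, equation (\ref{dA}) now forces $Z_i=J_i=0$ for all $i$. Then $\cM(v_\xi)=\cT(v_\xi)=0$, and $\cF$ equals the area. Since $V$ is transverse to the surface, the surface is minimal. This is (i).

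Taking $\dot p=0$ and using (\ref{v}), we get
$$\dot\cA=-2\pi\sum_i\langle m_i,\dot\tau_i\rangle+O^*(s^{4/3}|\dot\tau|).$$
By (\ref{mismatch}), this is (ii).

For (iii), the sheets have slope $O^*(s^{1/3})$. The areas of the catenoidal pieces and of the deleted disks are $O^*(s^{4/3})$, and $W$ and the added terms in $\cF$ are $O^*(s^2)$. This gives the crude bound
$$\cA+\pi W-(K+1)A=O^*(s^{1/3}).$$
Keep $p$ and $\tau/|\tau|$ fixed, apply this bound as the size decreases to $e^{-N^2}$, and integrate (ii) from there up to $s$. The result is (iii).
\end{proof}

\section{Prime Minimal Surfaces}
We combine Propositions \ref{well} and \ref{reduction} to prove Theorem \ref{local}, and then deduce the global results.

\subsection{Finding a critical point}
Let $X$ and $\omega_*$ be as in Proposition \ref{well}, and let $I=[1-N^{-2},1+N^{-2}]$. To $\omega=(p,\sigma)\in X$ and $\lambda\in I$ we associate the configuration
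$$\xi=(p,s\sigma),\qquad s=2\lambda e^{\cE(\omega)/2}.$$
It is admissible, with $e^{-CN\log N}\leq s\leq e^{-cN}$. The map $(\omega,\lambda)\mapsto\xi$ is a diffeomorphism from a neighbourhood of $X\times I$ onto an open set of configurations. By (\ref{WE}),
$$W=4e^{\cE(\omega)}\psi(\lambda),\qquad\psi(\lambda)=\lambda^2(1-2\log\lambda),\qquad\psi'(\lambda)=-4\lambda\log\lambda.$$
Set $\Psi=((K+1)A-\cA)/(4\pi)$. Parts (iii) and (ii) of Proposition \ref{reduction} give
\begin{equation}\label{Psi}
\Psi=e^{\cE(\omega)}\big(\psi(\lambda)+O(e^{-cN})\big),\qquad\partial_\lambda\Psi=e^{\cE(\omega)}\big(\psi'(\lambda)+O(e^{-cN})\big).
\end{equation}

\begin{lem}\label{critical}
$\Psi$ has a critical point in $X\times I$.
\end{lem}
\begin{proof}
We use Wa\.zewski's argument for the negative gradient flow of $\Psi$ in a product metric. On $I$ we have $\psi=1+O(N^{-4})$. By Proposition \ref{well}(iii) and (\ref{Psi}), every value of $\Psi$ on $\partial X\times I$ exceeds its maximum on $\{\omega_*\}\times I$. So a trajectory that starts on this segment can leave $X\times I$ only through one of the two faces $\lambda=1\pm N^{-2}$.

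By (\ref{Psi}), the flow points strictly outward on both faces. The sets of starting points that leave through the upper face and through the lower face are therefore open in $I$. They are disjoint, and each contains an endpoint of $I$. Since $I$ is connected, some trajectory stays in the compact set $X\times I$ for all positive time. It accumulates at a critical point.
\end{proof}

Let $\xi$ be the corresponding configuration, and let $f_N$ be the composition of $S_\xi(v_\xi)$ with the normal exponential map. By Proposition \ref{reduction}(i), $f_N$ is a minimal immersion of genus $\gamma$ with area $(N-\gamma+1)A-4\pi\Psi$. The area bounds in Theorem \ref{local} follow from (\ref{Psi}) and Proposition \ref{well}(ii). The image lies within distance $O^*(s)\leq e^{-cN}$ of $f(S^2)$.

\begin{remark}
So far, the topology of $\Sigma$ has been used only to identify that of $S$. Starting from any closed, connected, nondegenerate and unstable minimal immersion, the same argument gives minimal immersions of Euler characteristic $(K+1)\chi(\Sigma)-2N$.
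\end{remark}

\subsection{Primality}
The following lemma completes the proof of Theorem \ref{local}.

\begin{lem}
If $N$ is odd, then $f_N$ is prime and its image is not contained in $f(S^2)$.
\end{lem}
\begin{proof}
By Theorem \ref{factor}, $f$ descends to a prime immersion of $\Sigma/\Gamma$, where $\Gamma$ is either trivial or generated by a free isometric involution $\iota$. The group $\Gamma$ acts on $E$ and leaves the normal exponential map invariant. Since the prime immersion is somewhere injective, there is a non-empty open set $O\subset\Sigma$ with the following property: if two sufficiently short vectors of $E$ have the same exponential, and one of them lies over $O$, then they are in the same $\Gamma$-orbit.

Let $\Omega$ be the complement of the closed disks of radius $2r$ about the points of $\Gamma\cdot\{p_1,\dots,p_N\}$. These disks overlap at most in pairs and have small total area, so $\Omega$ is connected and meets $O$. Over $\Omega$, the surface $S_\xi(v_\xi)$ consists of minimal graphs $Y_0,\dots,Y_K$.

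Suppose the lemma fails. Then at each point of $O\cap\Omega$, the section $Y_0$ agrees with one of finitely many other minimal graphs. These are the zero section, the leaves $Y_\alpha$ with $\alpha\geq1$, and, if $\Gamma$ is non-trivial, the translates $\iota Y_\alpha$ with $\alpha\geq0$. One of them, say $Y'$, must agree with $Y_0$ on an open set. By unique continuation for minimal graphs \cite{Ar}, $Y'=Y_0$ on $\Omega$.

We claim that some $p_i$ has distance at least $\frac12N^{-5}$ from the centers of all the necks of $Y'$. Each such center is closer than this to at most one $p_i$, so the claim is clear if $Y'$ has at most $\gamma+1$ necks. The remaining case is $Y'=\iota Y_0$. If the claim failed there, the relation $d(p_i,\iota p_j)<\frac12N^{-5}$ would define an involution of $\{1,\dots,N\}$. It would have no fixed point, because $\iota$ moves every point a definite distance. This is impossible for odd $N$.

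For such an $i$, consider the annulus $2r<|x|<3r$ about $p_i$. Its intersection with $\Omega$ contains a radial segment joining the two boundary circles, since at most one other deleted disk meets it. Along this segment, $Y'$ has oscillation $O^*(s^{4/3})$. By (\ref{expand}) and (\ref{v}), the oscillation of $Y_0$ is $|\tau_i|\log\frac32+O^*(s^{4/3})$. Since $|\tau_i|>s/N$, this is a contradiction.
\end{proof}

\subsection{Generic metrics}
Let $M$ be closed, and let $\mathcal{U}$ be the set of smooth metrics that admit a nondegenerate and unstable minimal immersion of $S^2$. It is open, by the implicit function theorem and the continuity of the lowest eigenvalue.

Every metric in $\mathcal{U}$ has the property in Theorem \ref{main}. Indeed, the areas of the immersions $f_N$ tend to infinity. Their images approach $f(S^2)$ without lying in it, so each image occurs for only finitely many $N$. It remains to prove the density statements for $\mathcal{U}$.

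\begin{proof}[Proof of Theorem \ref{main}]
By White's theorem \cite{W1,W2}, bumpy metrics are dense. Let $g$ be bumpy. The universal cover of $M$ is diffeomorphic to $S^3$, by Perelman's solution of the Poincar\'e conjecture. The lifted metric is bumpy, because its minimal immersions project to $M$ with the same Jacobi operator. Every bumpy metric on $S^3$ has an embedded minimal sphere of Morse index one; this is part of the main theorem of \cite{HK}. Its projection to $M$ shows that $g\in\mathcal{U}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{higher}]
For $n\geq4$ and a generic metric, prime minimal maps have no branch points, whether or not their domains are orientable \cite{M1,M2}. Let $g$ be a bumpy metric with this property. Such metrics are $C^\infty$-dense. By \cite{SU}, there is a minimal map $S^2\to M$, and by Theorem \ref{factor} it covers a prime map of $S^2$ or $\mathbb{RP}^2$. In either case we obtain a nondegenerate minimal immersion $f:S^2\to M$.

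If $g$ has positive isotropic curvature, every non-constant harmonic sphere is unstable for the energy \cite{MM}. The area is at most the energy, with equality at $f$, so $f$ is unstable for the area. Hence $g\in\mathcal{U}$. Since positive isotropic curvature is an open condition, this proves the $C^\infty$-density statement.

In general, choose a disk in $f(S^2)$ with a tubular neighbourhood that meets no other part of the image. Let $\zeta\geq0$ be a non-zero bump function on the disk. In the tubular neighbourhood, with normal coordinate $y$, put
$$\varphi=-T\zeta\,|y|^2\chi(|y|/\epsilon),$$
and extend by zero. For the metric $e^{2\varphi}g$, the immersion $f$ is still minimal, and its Jacobi operator is $L-4T\zeta$. This operator has a negative eigenvalue for large $T$. It is invertible for $T$ outside a discrete set, because $L^{-1}\zeta$ is compact. Fix a $T$ with both properties. Then $e^{2\varphi}g\in\mathcal{U}$, and $\|\varphi\|_{C^1}\to0$ as $\epsilon\to0$.
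\end{proof}

\end{document}
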